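\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Pointwise multiple ergodic theorems along polynomials and primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Multiple ergodic averages of the form
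\[
\frac1N\sum_{n=1}^N f_1(T^{P(n)}x)f_2(T^{2P(n)}x)\cdots f_d(T^{dP(n)}x),
\]
with bounded $f_i$ and an integer polynomial $P$, are shown to converge almost everywhere. For any number of commuting transformations we obtain almost everywhere convergence, and a return times theorem, along the primes as well as along the integers.
\end{abstract}
\maketitle

\section{Introduction}
Polynomial multiple ergodic averages converge in norm \cite{Wal}, and the Furstenberg--Bergelson--Leibman conjecture \cite{BL} predicts that they converge almost everywhere. For non-linear iterates on arbitrary systems this is known for one polynomial \cite{Bo89} and for polynomials of distinct degrees \cite{KMT,KMPWW}. We prove it for arithmetic progressions of any length whose common difference is a polynomial. All transformations below are invertible and preserve a probability measure.

\begin{theorem}\label{thm:poly}
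Let $(X,\mu,T)$ be a system, $P\in\Z[n]$, $a_1,\dots,a_d\in\Z$, and $f_1,\dots,f_d\in L^\infty(X)$. Then
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N f_1(T^{a_1P(n)}x)\cdots f_d(T^{a_dP(n)}x)
\]
exists for almost every $x$.
\end{theorem}

Along the integers and along the primes the method covers commuting transformations.

\begin{theorem}\label{thm:rtt}
Let $T_1,\dots,T_d$ be commuting transformations of $(X,\mu)$ and $f_i\in L^\infty(X)$. For almost every $x$ the sequence $c_n=f_1(T_1^nx)\cdots f_d(T_d^nx)$ has the following property. For every $e\ge0$, all commuting transformations $S_1,\dots,S_e$ of any $(Y,\nu)$, and all $g_j\in L^\infty(Y)$, the averages of
\[
c_n\,g_1(S_1^ny)\cdots g_e(S_e^ny)
\]
over the integers $n\le N$, and over the primes $n\le N$, converge for almost every $y$.
\end{theorem}

Along the integers, the case $e=0$ was known for two powers of one transformation \cite{Bo90}, and recently for three positive powers and for consecutive powers of a mixing transformation \cite{Oa}; see \cite{Ob} for the singular integral related to two commuting transformations. Along the primes it was known for two powers \cite{FK}. The case $e=1$ contains Bourgain's return times theorem \cite{Bo89} and Zorin-Kranich's double return times theorem \cite{ZK}.

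The proofs rest on three estimates. Let $T_1,\dots,T_d$ commute, let the $f_i$ be real and bounded by $1$, and write
\[
A_N^w=\frac1N\sum_{h=1}^Nw(h)\,T_1^hf_1\cdots T_d^hf_d.
\]
A sequence $(A_N)$ has $J$ \emph{$\ep$-jumps} if there are $N_1<N_1'\le N_2<\dots<N_J'$ with $|A_{N_l}-A_{N_l'}|>\ep$. No constant below depends on the system or on the functions.

\begin{theorem}\label{thm:jump}
There is $C=C(d)$ such that for $0<\ep\le1/2$ the sequence $(A_N^1)$ has more than $\ep^{-C}$ $\ep$-jumps only on a set of measure at most $\ep$.
\end{theorem}

Let $\Lambda$ be either the von Mangoldt function or the weight that equals $P'(n)$ at $P(n)$ for all large $n$ and vanishes elsewhere. Here $P$ is non-constant with positive leading coefficient. Let $G(a/q)$ be $\mu(q)/\varphi(q)$, with the M\"obius and Euler functions, in the first case, and $\E_{n\bmod q}e(-aP(n)/q)$ in the second. Put
\[
\psi_q(h)=\sum_{a\in(\Z/q\Z)^\times}G(a/q)e(ah/q),\qquad w_Q=\sum_{Q/2<q\le Q}\psi_q .
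\]

\begin{theorem}\label{thm:major}
For all $a>0$ and $m<\infty$ there is $c>0$ such that
\[
\Big\|\sup_{N\ge\exp(Q^a)}|A_N^{w_Q}|\Big\|_1\lesssim Q^{-c},\qquad
\sup_{N\ge\exp(\log^2Q)}\|A_N^{w_Q}\|_m\lesssim Q^{-c}.
\]
The same bounds hold if $\psi_q$ is multiplied by a $\pm1$-valued multiplicative function of $q$.
\end{theorem}

\begin{theorem}\label{thm:minor}
Suppose that $\Lambda$ is the von Mangoldt function, or that $T_i=T^{a_i}$ with distinct non-zero $a_i$. Then for some $a>0$
\[
\Big\|A_N^\Lambda-\sum_{Q=2^l:\ \exp(Q^a)\le N}A_N^{w_Q}\Big\|_1\lesssim(\log N)^{-2}.
\]
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:poly} and~\ref{thm:rtt} assuming Theorems~\ref{thm:jump}--\ref{thm:minor}]
We may assume that $f_i$, $a_i$, $P$ are as above. We claim that there is $J(\ep)$ such that $(A_N^\Lambda)$ has more than $J(\ep)$ $\ep$-jumps only on a set of measure at most $\ep$. Since $\Lambda\ge0$ and $\sum_{h\le N}\Lambda(h)\sim N$, it suffices to consider large $N$ in a geometric progression with ratio close to $1$. Along it, Theorems~\ref{thm:major} and~\ref{thm:minor} make $\sup_N|A_N^\Lambda-A_N^w|$ arbitrarily small in $L^1$ for $w=\sum_{q\le Q_0}\psi_q$ with large dyadic $Q_0$. This weight is periodic, so Theorem~\ref{thm:jump} for powers of the $T_i$ proves the claim. Summation by parts gives Theorem~\ref{thm:poly}.

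For Theorem~\ref{thm:rtt} take the weight $1$ or the von Mangoldt function, and let $J(\ep)$ refer to $d+e$ transformations. Consider the set of $y$ at which the weighted averages of length at most $M$ have more than $J(\ep)$ $\ep$-jumps. Let $\beta_{M,q}(x,\ep)$ be its largest measure over all real $|g_j|\le1$ on $Y=(\Z/q\Z)^e$. The maximum is attained by rational-valued $g_j$, which can be chosen measurably in $x$. The jump bound on $X\times Y$ gives $\int\beta_{M,q}\le\ep$. By Calder\'on's transference, $\beta=\sup_M\liminf_q\beta_{M,q}$ bounds the corresponding measure for $M=\infty$ and every $Y$, and $\int\beta\le\ep$. Every $x$ with $\sum_l\beta(x,2^{-l})<\infty$ for all $e$ has the required property, after summation by parts.
\end{proof}

We do not treat general polynomial families. For the iterates $T_i^{P(n)}$ of commuting transformations only Theorem~\ref{thm:minor} is missing.

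The main technical result is Proposition~\ref{prop:model}, which approximates the product in $A_N^w$, simultaneously at all scales, by polynomially many periodic products. We use the coordinates of \cite{Tao08}, in which the $i$-th function does not depend on the $i$-th variable. For finitely many scales an inverse theorem holds trivially with some constant $K$, and in Section~\ref{sec:models} we show that it then holds with a power of $\log K$. The necessary information-theoretic estimate is proved in Section~\ref{sec:messages}. Theorems~\ref{thm:major} and~\ref{thm:minor} are proved in Sections~\ref{sec:major} and~\ref{sec:minor}.

\section{Messages}\label{sec:messages}
In this section and the next, $H$ is large, $C$ depends only on $d$, and \emph{polynomial} means at most $H^C$. Since $H$ can be replaced by a power, an exceptional probability $1/H$ can be replaced by any inverse polynomial. We use this freely in union bounds.

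Let $x=(x_1,\dots,x_d)$ be uniform on a product of intervals $\{0,\dots,3^{n_v}-1\}$. The ternary digits of each coordinate are revealed from the top down according to a fixed schedule, at most one digit at each time $k=1,\dots,k_*$. Let $\G_k^S$ be generated by the digits revealed by time $k$ and by the coordinates outside $S$. An \emph{$S$-blind} process is one adapted to $\G^S$, and an \emph{$S$-time} is a stopping time for $\G^S$, possibly infinite. By independence,
\begin{equation}\label{eq:commute}
\E(Y\mid\G_k^S)\text{ is $\G_k^{S\cup S'}$-measurable if $Y$ is $\G_k^{S'}$-measurable.}
\end{equation}

\begin{definition}
A \emph{team} is a family of disjoint non-empty sets of coordinates, called \emph{players}. A set of players is identified with its union. A process has \emph{size} $H$ if it changes at most $H$ times and its values are $H$-bit strings (a \emph{message}) or functions with $H$-bit values. Its successive values are its \emph{versions}. Its \emph{history} lists the versions so far and has polynomial size.
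\end{definition}

Thus an $A$-blind process is known to every player in $A$. The following result says that some player can be sent messages that this player already knows, at a cost independent of the number of digits.

\begin{proposition}\label{prop:fake}
For every team, every $H$, and every random time $\tau\le k_*$ there is a random player $\mathbf j$ with the following property. Let $j$ be a player, let $Z_i$, $i\ne j$, be $i$-blind messages of size $H$, and let $D_k$ be a $j$-blind set-valued process with
\[
\P(\mathbf j=j,\ Z_\tau\in D_\tau)\ge1/H.
\]
Then there are $(i\cup j)$-blind messages $Z_i'$ of size $H$ with $\P(\exists k:Z_k'\in D_k)\ge H^{-C}$.
\end{proposition}

We begin with three elementary lemmas. The first is a weak form of the stable committee theorem \cite{JMW}.

\begin{lemma}\label{lem:committee}
Every finite family of extended real random variables has a subfamily of at most $8m^2$ members whose minimum $Y_*$ satisfies $\P(Y<Y_*)\le1/m$ for every $Y$ in the family.
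\end{lemma}
\begin{proof}
If $4m+1$ members are drawn independently from any distribution, the first is strictly smallest with probability at most $1/4m$. By the minimax theorem there is a random $4m$-tuple whose minimum exceeds any fixed $Y$ with probability at most $1/4m$. Let $M(x)$ be a median of this minimum for fixed $x$. Then $\P(Y<M)\le1/2m$. Some union of $2m$ sampled tuples has minimum at most $M$ outside a set of probability $4^{-m}$.
\end{proof}

\begin{lemma}\label{lem:meet}
Given an $S$-time $\theta$ and an $S'$-time $\theta'$, there is a polynomial list of $(S\cup S')$-times which, outside probability $1/H$, meets $[\theta,\theta']$ whenever $\theta\le\theta'<\infty$.
\end{lemma}
\begin{proof}
By \eqref{eq:commute}, $a_k=\P(\theta'=k\mid\G_k^S)$ is $(S\cup S')$-blind. List the times at which $\sum_{l\le k}a_l$ reaches a new multiple of $1/2H$, up to $2H$. The sum exceeds $2H$ with probability at most $1/2H$. The event $B_k$ that $\theta\le k$ and no new multiple is reached in $[\theta,k]$ lies in $\G_k^S$, so $\sum_k\P(B_k,\theta'=k)=\E\sum_ka_k1_{B_k}\le1/2H$.
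\end{proof}

\begin{lemma}\label{lem:likelihood}
Let $W$ have $H$ bits, and let $p_k$ be the conditional probability of its actual value in some filtration. Then $1/p_k$ is a supermartingale in the filtration enlarged by $W$. Outside probability $1/H$ we have $p_k\ge4^{-H}$ and $p_{k'}\ge p_k/2H^3$ for all $k\le k'$.
\end{lemma}
\begin{proof}
For an event $B$ known at time $k$ we have $\E(1_B1_{W=w}/p_k)=\P(B,p_k(w)>0)$, and this cannot increase with $k$. Apply the maximal inequality at time $0$, where $\E(1/p_0)\le2^H$, and at the first times with $p_k\ge2^{-l}$, $0\le l\le2H$.
\end{proof}

Fix a team and a player $j$. Write $p_k(Z)$ for $\P(Z=z\mid\G_k^j)$ evaluated at $z=Z$. Call $Z$ \emph{tame} on a random interval if each player $i$ has a polynomial list of $i$-times such that, outside probability $1/H$,
\[
p_{k'}(Z)\le H^Cp_k(Z)
\]
whenever $k<k'$ lie in the interval and $(k,k']$ contains no listed time. A \emph{common time} is an $S$-time for the union $S$ of the team.

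The next two proofs adapt the counting argument for simultaneous messages from \cite{BGKL}. Given a common time $\rho$ and $r$ players $i$, take $m$ copies of each $x_i$ that are independent conditionally on what all players know at time $\rho$, the first copy being $x_i$ itself. This gives an \emph{array} of $m^r$ points, symmetric under permutations of the copies. If $Z_i$ is $\G_\rho^i$-measurable with $H$ bits, then it does not depend on the copy of $x_i$, so all values of these $Z_i$ on the array take only
\begin{equation}\label{eq:bits}
N=dHm^{r-1}
\end{equation}
bits. The auxiliary random digits of the copies are fixed at the end of each proof.

\begin{lemma}\label{lem:static}
If $\rho$ is a common time and $Z_i$, $i\ne j$, are $\G_\rho^i$-measurable with $H$ bits, then $Z$ is tame on $[\rho,\infty)$.
\end{lemma}
\begin{proof}
Form the array for all $i\ne j$ with $m=H^3$, and put $M=8Hm^r$. At each point, and for $0\le l\le2H$, let the passage time $\theta_l$ be the first $k\ge\rho$ with $p_k(Z)\ge M^{-l}$. If $\rho<\theta_l$ and $\theta_{l-1}<\infty$, call $[\theta_l,\theta_{l-1}]$ a \emph{climb}.

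Prescribe the $N$ bits and a sequence of $N$ pairs consisting of a point and a level $l$. The conditional probabilities of the prescribed values are martingales in the digits of $x_j$. Hence a climb that has not begun at a stopping time is completed with conditional probability at most $1/M$, and the $N$ climbs occur disjointly in the prescribed order with probability at most $M^{-N}$. By the union bound, the array has $N$ disjoint climbs with probability at most $2^{-N}$.

Call a climb lonely if it contains no passage time of another point. Lonely climbs of different points are disjoint. By symmetry, $x$ has one with probability at most $2^{-N}+N/m^r=O(H^{-2})$. A passage time of a point that does not use $x_i$ is an $i$-time; list all of these. If $p_{k'}>M^2\max_{\rho\le l\le k}p_l\ge M^24^{-H}$, then $(k,k']$ contains a climb, hence a listed time. Lemma~\ref{lem:likelihood} compares the maximum with $p_k$.
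\end{proof}

\begin{lemma}\label{lem:entropy}
Split the team as $A\sqcup B$ with $j\in A$ and $B\ne\emptyset$. Let $\rho$ be a common time, let $\zeta_v$, $v\in B$, be $\G_\rho^v$-measurable with $H$ bits, and let $\lambda\ge\rho$ be an $A$-time. There are a polynomial list of times $\ge\rho$, each an $(A\cup v)$-time for some $v\in B$, and $\G_\lambda^i$-measurable $U_i$, $i\in A\setminus\{j\}$, with polynomially many bits, such that the following holds. Let $\lambda'$ be the first listed time $\ge\lambda$, or $\infty$, and let $W_i$, $i\in A\setminus\{j\}$, be $\G_{\lambda'}^i$-measurable with $H$ bits. Outside probability $1/H$, the ratio $p_k(\zeta,U,W)/p_k(U,W)$ varies by at most a factor $4$ on $[\lambda,\lambda']$.
\end{lemma}
\begin{proof}
Form the array for $B$ with $m=H^3$, and let $\boldsymbol\zeta$ consist of the $N$ bits \eqref{eq:bits}. On each atom of $\G_k^A$, $k\ge\rho$, consider the entropy functional (compare \cite{Tao06})
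\[
h_k=\min_U\big(\mathrm{Ent}(\boldsymbol\zeta\mid U,x_{A\setminus\{j\}})+H^{-3}|U|\big).
\]
Here $U=(U_i)$, the function $U_i$ does not depend on $x_i$, and $|U|$ counts bits. Restricting $U$ to smaller atoms shows that $h_k\in[0,N]$ is a supermartingale in the digits of $x_A$. List the values of $\lambda$ at the other points of the array. The intervals $[\lambda,\lambda')$ belonging to the different points are disjoint, so by symmetry $\E(h_\lambda-h_{\lambda'})\le N/m^r=O(H^{-2})$. Let $U$ be a minimizer at time $\lambda$. Since $(U,W)$ competes at time $\lambda'$, the conditional mutual information satisfies
\[
I(\zeta;W,\G_{\lambda'}^j\mid U,\G_\lambda^j)=O(H^{-2}).
\]
Let $r_k$ be the ratio in the statement divided by the conditional probability of $\zeta$ given $U$ and $\G_\lambda^j$. As in Lemma~\ref{lem:likelihood}, $1/r_k$ is a supermartingale of mean at most $1$. So $\log r_k$ is a submartingale, and its mean at $\lambda'$ is the above information. Stop when $r_k$ leaves $(1/2,2)$. The non-negative function $\log r+1/r-1$ exceeds $1/6$ outside this interval, and the claim follows.
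\end{proof}

\begin{lemma}\label{lem:tame}
For $i\ne j$ let $\theta_i$ be an $(i\cup j)$-time and let $Z_i$ be $\G_{\theta_i}^i$-measurable with $H$ bits. Then $Z$ is tame on $[\max_i\theta_i,\infty)$.
\end{lemma}
\begin{proof}
By induction on the size of the team. Call the other players $1,\dots,r$, work on the event $\theta_1\le\dots\le\theta_r<\infty$, and intersect all intervals with $[\theta_r,\infty)$. Tameness passes to the union of boundedly many closed intervals with consecutive common endpoints. By a union bound, a random member of a polynomial list of $S$-times can be treated as an $S$-time. Starting from $\rho_0=0$ we find common times $\rho_a\ge\theta_a$ such that $Z$ is tame up to $\rho_a$. Lemma~\ref{lem:static} then covers $[\rho_r,\infty)$.

Given $\rho_a$, put $A=\{a+1,\dots,r,j\}$. Repeated use of Lemma~\ref{lem:meet} gives an $A$-time in $[\theta_{a+1},\theta_r]$. Let $\lambda$ be the maximum of this time and $\rho_a$, so that $Z$ is tame up to $\lambda$. If $A$ is not the whole team, apply Lemma~\ref{lem:entropy} with $\zeta_v=Z_v1_{\theta_v\le\rho_a}$ and $W_i=Z_i1_{\theta_i\le\lambda'}$. The inductive hypothesis for the team $A$, with times $\max(\theta_i,\lambda)$, applies to $(Z_i,U_i)_{i\in A\setminus\{j\}}$. All cutoff events are known to $j$, so $(Z,U)$ is tame on $[\lambda,\lambda']$. By Lemma~\ref{lem:likelihood} the ratio $p_k(Z,U)/p_k(Z)$ drops at most polynomially, so $Z$ is also tame there. Continue with $\lambda'$ and $A\cup\{v\}$. After at most $a$ steps we reach a common time $\rho_{a+1}$.
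\end{proof}

We will simulate functions by multiplicative weights, in the spirit of \cite{JP}. Let $\kappa$ be a probability vector on $\{0,1\}^H$, let $|\phi|\le1$, and write $\phi(\kappa)$ for the mean of $\phi$. The \emph{$\ep$-update} $\kappa'$ of $\kappa$ by $\phi$ is obtained by normalizing $\kappa e^{\ep\phi}$ and mixing in the uniform distribution with weight $\ep^2/8$. By Hoeffding's lemma,
\begin{equation}\label{eq:mw}
\log\frac{\kappa'(f)}{\kappa(f)}\ge\ep(\phi(f)-\phi(\kappa))-\tfrac34\ep^2,\qquad
0\le-\log\kappa'(f)\le H+\log\frac8{\ep^2}.
\end{equation}
Samples from such vectors are generated from independent uniform noise $\xi\in[0,1]$.

In the next lemma $O$ is a set of coordinates outside the team, split into two groups $t,y$. The symbol $\cL_k$ denotes the law of a function of $(t,y,\xi)$ when $(t,y)$ is uniform subject to the digits revealed by time $k$.

\begin{lemma}\label{lem:sampler}
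Let $\cT$ be a non-empty finite family of functions of $(t,y)$. For each non-empty set $A$ of players let $F_A$ be an $(O\cup A)$-blind process of size $H$ whose values are functions of $(t,y)$. There are $(O\cup A)$-blind processes $\tilde F_A$ of polynomial size, whose values are functions of $(t,y,\xi)$ depending on $t$ only through polynomially many members of $\cT$, such that outside probability $1/H$
\[
\|\cL_k(y,\psi,F_k)-\cL_k(y,\psi,\tilde F_k)\|_{TV}\le1/H\qquad\text{for all $k$ and all }\psi\in\cT^H.
\]
\end{lemma}
\begin{proof}
By induction on the size of the team. For a fixed team we remove the $F_A$ in order of increasing $|A|$. Let $F_A$ be next. Every remaining process is blind to some player $v\notin A$; let $G_v$ be the history of those assigned to $v$. Put $\ep=1/4H$ and let $\delta$ be a small inverse polynomial.

Regard $G_v$ as a function of $(t,y,x_A)$. Keep a copy, and refresh it whenever it is wrong for more than a proportion $\delta$ of the currently possible $x_A$. The copy is $(O\cup A\cup v)$-blind. At each refreshment $G_v$ has changed since the previous one with conditional probability at least $\delta$. So outside probability $\delta$ we may stop after polynomially many. Apply the inductive hypothesis with accuracy $\delta$ to these copies and the players outside $A$, with $(y,x_A)$ in place of $y$. As tests take all one-bit functions of $(t,y)$ and all functions whose $x_A$-sections lie in $\cT$. Let $U_v$ be the history of the tests of the first kind used by the resulting $\tilde G_v$. For fixed $x_A$, $\tilde G$ is a function of $y$, $\xi$, $U$, and $H_1$ members of $\cT$, with $H_1$ polynomial.

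Maintain probability vectors $\kappa(t,y)$, reset to uniform when $F_A$ changes. At each time perform $\ep$-updates as long as some function $\phi(\,\cdot\,;y,U,\psi)$ with $\psi\in\cT^{H+H_1}$ and $|\phi|\le1$ makes the current mean of $\phi(F_A)-\phi(\kappa)$ exceed $\ep$. This process is $(O\cup A)$-blind. The current mean of $-\log\kappa(F_A)$ is a martingale between updates and resets. By \eqref{eq:mw} their expected number is at most a polynomial $R$ that does not depend on $\delta$. Put
\[
\Delta_k=\max_{\psi\in\cT^H}\|\cL_k(y,\psi,G,F_A)-\cL_k(y,\psi,G,\text{sample of }\kappa)\|_{TV}.
\]
Neither $F_A$ nor the sample with fixed noise depends on $x_A$. Replacing $G$ by $\tilde G$ therefore costs $O(\delta)$ on average over $x_A$, and leaves a distance at most $\ep$. Hence $\E(\Delta_\sigma-\ep)_+=O(\delta)$ for every $(O\cup A)$-time $\sigma\le k_*$.

Cut time after every $k$ at which a change of $(F_A,\kappa)$ at time $k+1$ is possible given $\G_k^{O\cup A}$. The change then has conditional probability at least $1/3$, so the expected number of pieces is $O(R)$. On each piece $\Delta_k$ is a $\G^O$-submartingale, by convexity and because $G_{k+1}$ determines $G_k$. Doob's inequality on the first $O(HR)$ pieces gives $\sup_k\Delta_k\le2\ep$ outside probability $1/4H$, if $\delta$ is small. At a similar cost we stop after polynomially many updates.

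Now $\kappa$ is a function of $y$, $U$, and polynomially many members of $\cT$. Append $U_v$ to $F_{A\cup\{v\}}$, simulate the remaining processes against correspondingly longer tuples, and let $\tilde F_A$ be a fresh sample of $\kappa$ evaluated at $\tilde U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fake}]
Let $m_1,\dots,m_{d+1}$ be powers of $H$ with rapidly increasing exponents. For each $s$ and each player $i$ apply Lemma~\ref{lem:committee} with $m=m_s$ to the variables $-\theta1_{\theta\le\tau}$, where $\theta$ ranges over the $i$-times. Add the time $0$ and the earlier lists to the resulting list. Let $\sigma_s$ be the last time $\le\tau$ in the $s$-th lists, and let $j_s$ be its owner. Every time $\theta$ of any player satisfies
\begin{equation}\label{eq:last}
\P(\sigma_s<\theta\le\tau)\le1/m_s.
\end{equation}
Two of the $j_s$ coincide. Let $\mathbf j$ be such a player.

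We shrink the given event in several steps, keeping its probability inverse polynomial. Fix $s<s'$ with $j_s=j_{s'}=j$. By \eqref{eq:last} we may assume that $Z$ does not change in $(\sigma_s,\tau]$. Fix the listed time that equals $\sigma_s$ and the numbers of the current versions. Lemma~\ref{lem:meet} lets us fix $(i\cup j)$-times $\theta_i\le\sigma_s$ such that $Y=(Z_{i,\theta_i})_i$ equals $Z_\tau$. The remaining probability is at least $m_s^{-C}$. By Lemma~\ref{lem:tame} and \eqref{eq:last} for $s'$ we may assume $p_\tau(Y)\le H^Cp_\sigma(Y)$, where $\sigma=\sigma_{s'}$ is a fixed $j$-time.

From time $\theta_i$ on, regard $Y_i$ as a function of $t=x_j$. Lemma~\ref{lem:sampler} with $\cT=\{0\}$ gives $(i\cup j)$-blind $\tilde Y_i(\xi)$ whose joint law $\tilde p$ at time $\sigma$ approximates $p_\sigma$ with any prescribed inverse polynomial accuracy. So we may also assume $p_\tau(Y)\le M\tilde p(Y)$ with polynomial $M$. For each value $z$ stop at the first $k\ge\sigma$ with $z\in D_k$ and $p_k(z)\le M\tilde p(z)$. Summing over $z$ gives
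\[
H^{-C}\le\P\big(\exists k\ge\sigma:Y\in D_k,\ p_k(Y)\le M\tilde p(Y)\big)\le M\,\E\,\tilde p\Big(\bigcup_{k\ge\sigma}D_k\Big).
\]
Fix $\xi$ and the numbers of the versions $\tilde Y_{i,\sigma}$. Let $Z_i'$ switch to this version when it appears.
\end{proof}

\section{Periodic models}\label{sec:models}
Fix $n\ge s_0\ge d+2$ and put $\vartheta=3^{-s_0}$, $n_v=n+v$, $x_0=x_1+\dots+x_d$. We always assume $H\ge1/\vartheta$. Time is divided into \emph{stages} $s=n,n-1,\dots,s_0$. During stage $s$ exactly the last $s+v$ digits of $x_v$ are unrevealed. Meanwhile the \emph{cell} $I_k$ runs through $2/(3\vartheta)-1$ consecutive triadic intervals of length $\vartheta3^s$, the middle one containing the conditional mean of $x_0$. Between stages $d$ digits are revealed and the cell is kept. Write $\av{\cdot}_k$ for the mean over $t\in I_k$.

A time is \emph{$S$-good} if the law of $x_0$ given $\G_k^S$ is constant on $I_k$ and gives it mass at least $3^{-d}\vartheta$. It is \emph{good} if this holds for all $S\ne\emptyset$. A stage is \emph{central} if the $v+d+2$ leading unrevealed digits of each $x_v$ equal $1$. Any two given stages are both central with probability $\gtrsim_d1$. In a central stage the cells cover $x_0+[1,3^{s-2}]$. All its times are good, because the longest unknown summand dominates the others, so that the law of their sum is flat within $3^s/2$ of its center.

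A \emph{field} is a process whose values are functions of $t\in\Z$; only a finite range of $t$ matters. A \emph{payoff} of size $H$ is a deterministic family of functions $\Pi_\alpha(t,f)\in[-1,1]$ of $t$ and of the values $f$ of some fields, indexed by \emph{advice} $\alpha\in\{0,1\}^H$. Each $\Pi_\alpha$ has a period at most $2^H$ in $t$. We suppress $t$ and put $\val_k(F)=\max_\alpha\av{\Pi_\alpha(F_k)}_k$.

\begin{proposition}\label{prop:model}
Let $F_i$, $1\le i\le d$, be $\{i\}$-blind fields and $\Pi$ a payoff, all of size $H$. There are $\{i\}$-blind messages $Z_i$ of polynomial size and deterministic functions $\Theta_i(z,t,\xi)$, which for each $z$ have a period at most $2^{H^C}$ in $t$, such that outside probability $1/H$
\[
|\av{\Pi_\alpha(F_k)}_k-\E_\xi\av{\Pi_\alpha(\Theta(Z_k,\cdot,\xi))}_k|\le1/H\qquad\text{for all $\alpha$ and all good }k.
\]
\end{proposition}

We first describe a greedy construction. An \emph{$S$-procedure} assigns to each $t$, in an $S$-blind way, a state and a potential in $[0,H]$. Apart from at most $H$ resets they change only by updates. An update takes place at an $S$-good time, affects only $I_k$, and lowers the mean potential there by at least $1/H$. Several updates may occur at one time. The current \emph{word} lists the updates since the last reset whose cells contain $I_k$. Since the cells are triadic and do not grow, it determines the state on $I_k$.

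\begin{lemma}\label{lem:energy}
Outside probability $4^{-H}$, the number of updates and the number of changes of the word are polynomial.
\end{lemma}
\begin{proof}
The conditional mean of the potential at $x_0$ is a martingale between updates and resets, and each update lowers it by $H^{-C}$. So the expected number of further updates is polynomial given any past, which implies exponential tails. The word changes otherwise only if an endpoint of an updated cell lies within $C3^s$ of $x_0$. This happens $l$ or more stages after that update with probability $O(3^{-l})$.
\end{proof}

We abort the procedure if these bounds are exceeded. Suppose that updates are proposed, in an $S$-blind way, by a finite class of \emph{candidates}. After the $l$-th update or reset, apply Lemma~\ref{lem:committee} to the first times at which the candidates propose an acceptable update of the present state. Make the next update when a member of the selected subfamily first proposes one. For any $m$ we thus obtain a procedure that uses $(Hm)^C$ deterministically chosen candidates, and for which every candidate satisfies
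\begin{equation}\label{eq:stable}
\P(\text{it has an acceptable proposal left at the end of some time step})\le1/m.
\end{equation}
After an abort no proposal is acceptable.

The main example is a \emph{predictor} for one argument $f$ of a payoff. Its state is a probability vector $\kappa(t)$, reset to uniform when $f$ changes, with potential $-\log\kappa(t)(f(t))$. A proposal consists of $\alpha$ and a function $g(t)$ supplying the other arguments. It is acceptable at an $S$-good time if
\[
\av{\Pi_\alpha(f,g)-\Pi_\alpha(\kappa,g)}_k>\ep,
\]
where $\ep=1/CH$, and then triggers the $\ep$-update by $\Pi_\alpha(\cdot,g)$. By \eqref{eq:mw} this is a procedure with a polynomial parameter. The \emph{residual payoff} $\frac12(\Pi_\alpha(f,\cdot)-\Pi_\alpha(\kappa,\cdot))$ is a payoff for the field that consists of $f$ and the proposals in the word. Both have polynomial size, \emph{however complicated the candidates are}. (To keep the period small, the $\alpha$'s of the word are repeated in the advice. The payoff is $0$ if they do not match or if the procedure was aborted.)

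\begin{definition}
Let each player $v$ of a team have a $v$-blind field $F_v$. A \emph{substitute} of size $H'$ for player $i$ consists of $(i\cup v)$-blind fields $F_v'$, $v\ne i$, of size $H'$ and of \emph{decoders} $\rho_\beta$, $\beta\in\{0,1\}^{H'}$. These are deterministic maps from $t$ and the values of $F'$ to values of $(F_v)_{v\ne i}$, each with a period at most $2^{H'}$ in $t$.

Property $\cP(H,\delta;H',\delta')$ is the following. For all teams, players $i$, fields and payoffs of size $H$, numbers $a$, and random times $\tau$ with
\begin{equation}\label{eq:hyp}
\P(\tau\text{ is good},\ \val_\tau(F)>a)\ge\delta,
\end{equation}
some substitute of size $H'$ satisfies
\[
\P\big(\exists\text{ $i$-good }k\ \exists\beta:\val_k(F_i,\rho_\beta(F'))>a-1/H\big)\ge\delta'.
\]
In the weaker property $\cP^*$ we may choose a random player $\mathbf j$, depending only on the team, $\tau$, and $H$, and intersect the event in \eqref{eq:hyp} with $\{\mathbf j=i\}$. The \emph{dense} form with bound $H'$ asserts the property for all $H$ with $\delta=1/H$, $\delta'=1/H'$. In the \emph{sparse} form $\delta=2^{-H}$, $\delta'=2^{-H'}$.
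\end{definition}

A substitute is a candidate that proposes all functions $\rho_\beta(F_k')$. If $\cP$ applies to the residual payoff and $m>1/\delta'$, then \eqref{eq:stable} shows that replacing $f$ by $\kappa$ loses at most $2\ep$ against the true fields, for all $\alpha$ and at all good times, except with probability $\delta$ and in case of an abort. Under $\cP^*$ the same holds at time $\tau$ on $\{\mathbf j=i\}$.

\begin{lemma}\label{lem:star}
Let $L\ge2$. In either form, $\cP^*$ with bound $(LH)^C$ implies $\cP$ with bound $(LH)^{C'}$.
\end{lemma}
\begin{proof}
By induction on the size of the team. Choose $\mathbf j$ for a sufficiently large power of $H$, and restrict the event in \eqref{eq:hyp} to its most popular value $j$. If $j=i$ we are done. Otherwise replace $F_j$ by a predictor whose candidates are the substitutes for $j$. This loses $2\ep$ on at least half of the event. In the sparse case fix, by pigeonholing, the polynomially many substitutes that occur in the word. In the dense case keep all $(LH)^C$ substitutes used.

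Append the histories of their fields $F_v'$ to $F_v$, and move the description of the word into the advice. This gives an instance of \eqref{eq:hyp} without $j$ and with parameter $(LH)^C$. The inductive hypothesis gives a substitute for $i$. Add to it the $(i\cup j)$-blind fields that were appended to $F_i$, and let the decoders sample the value of $F_j$ from $\kappa$. The noise, rounded to polynomially many bits, becomes part of $\beta$, since a maximum is at least a mean.
\end{proof}

Let $b\ge2$ be an exponent to be chosen. Write $\mathrm D(K)$ for the dense form of $\cP$ with bound $KH^b$, where $K\ge2$. Constants $C_b$ may depend on $b$, but constants $C$ do not.

\begin{lemma}\label{lem:long}
Assume $\mathrm D(K)$. Let the fields and the payoff have size $H$, and let $J$ contain at most one player. For $i\notin J$ there are $i$-blind messages $Z_i$, $(i\cup J)$-blind fields $U_i$ (absent if $J=\emptyset$), and deterministic $\Theta_i$ with the following property. Outside probability $1/H$, replacing these $F_i$ by $\Theta_i(Z_i,U_i,t,\xi)$ and averaging in $\xi$ changes $\av{\Pi_\alpha(F)}_k$ by at most $1/H$ for all $\alpha$ and all good $k$. The sizes, and for fixed $Z_i$ the logarithm of the period of $\Theta_i$, are at most $(KH)^{C_b}$.
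\end{lemma}
\begin{proof}
Close the payoff under change of sign. We work with $A$-blind fields $F_A$ indexed by sets of players, and remove those with $A\cap J=\emptyset$ in order of increasing $|A|$. When $F_A$ is next, every other field is blind to a player outside $A$. Merge $A$ into one player, and use $\mathrm D(K)$ to replace $F_A$ by a predictor. Append the histories of the substitutes used to the fields $F_{A\cup\{v\}}$. The state is a deterministic function of these and of an $A$-blind message $Z_A$ describing the word. Include the value of $Z_A$ in the advice, so that later steps are valid for all its values.

Finally, sample the removed fields from their predictors in reverse order. The sample of $F_i$ involves only messages $Z_A$ with $i\in A$ and remaining fields $F_A$ with $\{i\}\cup J\subset A$.
\end{proof}

\begin{lemma}\label{lem:sparse}
$\mathrm D(K)$ implies $\cP^*(H,2^{-H};H,2^{-LH})$ with $L=C_b\log K$.
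\end{lemma}
\begin{proof}
Let $M=(K2^H)^{C_b}$ with $C_b$ large, and take $\mathbf j$ from Proposition~\ref{prop:fake} with parameter $M$. Given $j$, apply Lemma~\ref{lem:long} with $J=\{j\}$ and parameter $2^{H+2}$. On half of the event in the hypothesis, a proportion $1/4H$ of the values of $\xi$ give a payoff exceeding $a-1/H$. Fix a popular $\xi$. At $j$-good times let
\[
D_k=\{z:\val_k(F_j,\Theta(z,U,\cdot,\xi))>a-1/H\},
\]
and otherwise let $D_k=\emptyset$. This process is $j$-blind, so Proposition~\ref{prop:fake} supplies $Z'$. The fields $\Theta_i(Z_i',U_i,\cdot,\xi)$ are $(i\cup j)$-blind, and only $H$ bits of their values matter. Keep one version of each, losing a factor $M^C$ in probability, and use the identity decoder.
\end{proof}

The next two lemmas return from the sparse form to the dense form without losing the logarithm.

\begin{lemma}\label{lem:response}
Assume the sparse form of $\cP$ with bound $(LH)^C$. Let $f$ be an $i$-blind field and $\Pi$ a payoff without advice, both of size $H$. There are $H^C$ functions $g^l$, chosen in an $i$-blind way at times $\sigma_l$, such that for any fields $G$ of size $H$ of the other players, outside probability $2^{-H}$,
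\[
\av{\Pi(f,G)}_k\le\max_{l:\sigma_l\le k}\av{\Pi(f,g^l)}_k+1/H\qquad\text{for all good }k.
\]
Each $g^l$ equals $\rho_\beta(F'_{\sigma_l})$ for one of $2^{(LH)^C}$ fixed substitutes of size $(LH)^C$.
\end{lemma}
\begin{proof}
Run the procedure with state $g(t)$, initially constant, and potential $1-\Pi(f,g)$. A substitute may overwrite $g$ on $I_k$ if this gains $1/4H$. Changes of $f$ count as resets. If the conclusion failed, then $\cP$ for the payoff $\frac12(\Pi(f,\cdot)-\Pi(f,g))$, set to $0$ after an abort, would contradict \eqref{eq:stable} with $m=2^{(LH)^C}$.
\end{proof}

\begin{lemma}\label{lem:dense}
The sparse form of $\cP$ with bound $(LH)^C$ implies the dense form of $\cP^*$ with bound $(LH)^{C'}$.
\end{lemma}
\begin{proof}
We may assume $H\ge L$. Take $\mathbf j$ from Proposition~\ref{prop:fake} for a large power of $H$, and let $E\subset\{\mathbf j=j\}$ be the event in the hypothesis. A \emph{tabulated field} of \emph{type} $A$ with \emph{owner} $i\in A\setminus\{j\}$ is a field $w_k^{Z_k}$, where $Z$ is an $i$-blind message and the $w^z$ are $A$-blind fields, all of polynomial size. Each $F_i$, $i\ne j$, is tabulated with type $\{i\}$. We will replace these by tabulated fields whose types contain $j$, followed by decoders, so that the value at time $\tau$ exceeds $a-1/H$ on a polynomial proportion of $E$. All tables are then $j$-blind. Proposition~\ref{prop:fake}, applied as in Lemma~\ref{lem:sparse}, replaces the messages by $(i\cup j)$-blind ones, and this gives the required substitute.

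Combine fields with the same type and owner, and enlarge $H$ to bound all current sizes and $1/\P(E)$. Let $A$ be a smallest type not containing $j$. Apply Proposition~\ref{prop:fake} to the team of owners of fields of type $A$, and restrict $E$ to the most popular value $i$ of the random player. Let $f$ be the field of type $A$ owned by $i$. Let $w^Z$ denote the other fields of type $A$, and $G$ all remaining fields, including $F_j$. By including version numbers in the indices, we may assume that each table entry of type $A$ is a single function that becomes available at an $A$-time. We will replace $f$ by a predictor. Let $R$ be the polynomial bound on its number of updates.

First we prepare proposals. A \emph{formal word} $\omega$ is an index $z_0$ for the table of $f$, followed by at most $R$ letters $(\alpha,z,l)$. It defines a state $\kappa^\omega$ recursively, starting from the uniform one. Given $\omega,\alpha,z$, merge $A$ into one player and apply Lemma~\ref{lem:response}, with a parameter $H_2$, to
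\[
\tfrac12\big(\Pi_\alpha(w^{z_0},w^z,\cdot)-\Pi_\alpha(\kappa^\omega,w^z,\cdot)\big).
\]
The functions needed to compute this form an $A$-blind field, switched on when all are available, whose size is polynomial in $H$ independently of $H_2$. The letter $(\alpha,z,l)$ stands for the update with proposal $(\alpha,(w^z,g^l))$.

For fixed values of the messages, each field in $G$ is blind to a player outside $A$. There are at most $(2^{H^C}H_2^C)^{R+1}$ choices of $\omega$, $\alpha$, and values of all messages. This is less than $2^{H_2}/H^2$ for a suitable polynomial $H_2$. Outside probability $H^{-2}$, Lemma~\ref{lem:response} therefore holds for all choices at once.

Now run an $i$-blind predictor for $f$. Its candidates are the tuples $Z'$ of $(i\cup i')$-blind messages, where $i'$ ranges over the other owners. A candidate proposes all letters $(\alpha,Z_k',l)$ whose functions are available. Let $D_k$ be the set of $z$ for which some letter $(\alpha,z,l)$ is still acceptable at the end of time $k$. If replacing $f$ by the predictor loses more than $2\ep$ at time $\tau$, then $Z_\tau\in D_\tau$, apart from the above exception and aborts. Were this to happen on half of $E$, Proposition~\ref{prop:fake} would contradict \eqref{eq:stable} for a polynomial $m$. So the replacement succeeds on half of $E$.

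The predictor is computed from two kinds of data. The functions $w^z$, where $z$ is a past value of one of the polynomially many candidates used, form tabulated fields of type $A$ with the other owners. Each $g^l$ is decoded from versions of $(A\cup v)$-blind fields, $v\notin A$, which $i$ has selected from fixed tables with $2^{H^C}$ entries. These form tabulated fields of types $A\cup\{v\}$ with owner $i$. The word, the choices of decoders, and the noise go into $\beta$. Thus $i$ no longer owns a field of type $A$, no new owner of that type has appeared, and all other new types are larger. The process ends after boundedly many steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Property $\mathrm D(K)$ holds when $K$ is the number of points $x$: as a substitute take the values of the fields at one point of the event \eqref{eq:hyp}. By Lemmas~\ref{lem:sparse}, \ref{lem:star}, \ref{lem:dense}, and \ref{lem:star} again, $\mathrm D(K)$ implies the dense form with bound $(C_bH\log K)^{C_*}$, where $C_*$ does not depend on $b$. Choose $b=C_*$. Then $\mathrm D(K)$ implies $\mathrm D((C_b\log K)^b)$. By iteration, $\mathrm D(K)$ holds with $K$ depending only on $d$. Apply Lemma~\ref{lem:long} with $J=\emptyset$.
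\end{proof}

To pass to a dynamical system, fix $\omega\in X$, write $T^x=T_1^{x_1}\cdots T_d^{x_d}$, and put
\begin{equation}\label{eq:transfer}
F_i(t)=f_i(T_i^{t-x_0}T^x\omega),
\end{equation}
rounded to $H$ bits. This field does not depend on $x_i$, and $A_N^w(T^x\omega)$ is the mean of $w(t-x_0)\prod_iF_i(t)$ over $x_0+[1,N]$. Assign $N$ to the stage with $3^{s-3}<N\le3^{s-2}$. For random $\omega$, the point $T^x\omega$ has law $\mu$ and is independent of $x$.

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
It suffices to consider $N\le3^{n-2}$. Apply Proposition~\ref{prop:model} to the payoff $\prod_iF_i$ with $H=1/\vartheta\approx C/\ep$. Call a stage exceptional if a message changes during or just before it, or if its cells are not $H$ times longer than the bound for the period of the model. There are polynomially many such stages, and each meets $O(1/\ep)$ of the jump intervals $[N_l,N_l']$; the same bound covers the $N$ below the last stage. No other jump can have both endpoints in central stages, since both averages would be within $O(1/H)$ of the mean of one periodic function. Hence, outside probability $1/H$, only $H^C$ jumps have central endpoints. On the other hand, given $T^x\omega$ and $J$ jumps, with probability $\gtrsim1$ a proportion $\gtrsim1$ of them have central endpoints.
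\end{proof}

\section{Major arcs}\label{sec:major}
In this section $Q$ is large and $w=\sum_{Q/2<q\le Q}\psi_q$. Here $\psi_q$ is any real function with $|\psi_q|\le Q$ whose frequencies are reduced fractions with denominator $q$. An interval is \emph{long} if its length is at least $\exp(c\log^2Q)$, where $c>0$ may decrease boundedly many times. On long intervals, means of trigonometric polynomials with denominators and coefficients $Q^{O(1)}$ equal their complete means up to $O_A(Q^{-A})$. We omit such errors.

A \emph{mixture} is a function $\Phi(h)=\E_\xi\prod_iT_i^hf_{i,\xi}$ with real $|f_{i,\xi}|\le1$. For a long interval $J$ put
\[
E=\E_{h\in J}\Phi(h)w(h),\qquad\eta=\max_{q,r}|\E_{h\in J}\Phi(h)\psi_q(h+r)|/\|\psi_q\|_\infty.
\]
Call $w$ \emph{admissible} if, for a fixed $c>0$, all systems, mixtures, and long intervals satisfy
\begin{equation}\label{eq:adm}
\|E\|_2\lesssim Q^{-c},\qquad\mu\{|E|>Q^\ep(\eta+Q^{-1})^c\}\lesssim_{\ep,A}Q^{-A}\quad(\ep,A>0).
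\end{equation}
By interpolation this implies $\|E\|_m\lesssim Q^{-c_m}$ for every $m<\infty$.

\begin{lemma}\label{lem:max}
If $w$ is admissible and $a>0$, then $\|\sup_{N\ge\exp(Q^a)}|A_N^w|\|_1\lesssim Q^{-c'}$.
\end{lemma}
\begin{proof}
We use \eqref{eq:transfer}. By independence it suffices to take the supremum over central stages. Apply Proposition~\ref{prop:model} to the payoffs $\prod_iF_i(t)\,\psi_q(t+r)/\|\psi_q\|_\infty$ twice: a \emph{coarse} model has $H=1/\vartheta\approx Q^\gamma$ with $\gamma$ small, and a \emph{fine} model has $H=1/\vartheta\approx Q^{20}$. On the box determined at a given stage, each tuple of versions that have already appeared defines a mixture for the coordinate shifts. So does $\Phi=\prod_iF_i$. Embedding the box in a torus of comparable size makes \eqref{eq:adm} applicable.

We claim that outside probability $O(Q^{-10})$
\begin{equation}\label{eq:dom}
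|E|\lesssim Q^\ep(\eta+Q^{-1})^c
\end{equation}
holds for $\Phi-\Phi'$ on $I-x_0$. Here $\Phi'$ is $0$ or any available coarse model, and $I$ is any interval made of fine cells of a central stage with $3^s\ge\exp(Q^a)$. For $3^s\le\exp(Q^C)$, approximate $I-x_0$ with relative error $Q^{-10}$ by one of $Q^{O(1)}$ deterministic intervals and use a union bound. At larger stages replace $\Phi$ on each fine cell by its fine model, which changes $E$ and $\eta$ by $O(Q^{-10})$. The cells are now much longer than all periods, so we may average over one fixed long interval instead. The list of a player's messages throughout a stage is again blind to that player and has $Q^{O(1)}$ versions. Hence the average of the fine models over the cells in $I$ is one of $Q^{O(1)}$ mixtures. A union bound on the boxes of the last of these stages proves the claim.

There are $Q^{C\gamma}$ coarse models, with periods at most $\exp(Q^{a/2})$. By the first bound in \eqref{eq:adm}, outside probability $Q^{-c/2}$ they all have $|E|\lesssim Q^{-c/2}$ on every coarse cell. Where the coarse approximation is valid, \eqref{eq:dom} therefore gives $|E|\lesssim Q^{\ep-c\gamma}$ for $\Phi$ on every coarse cell. The interval $x_0+[1,N]$ consists of coarse cells, two intervals of fine cells of relative length $O(Q^{-\gamma})$, and a negligible remainder. On these two intervals, and on the events where the coarse estimates fail, use \eqref{eq:dom} with $\Phi'=0$. Where the claim fails use $|w|\le Q^2$. Take $\ep$ small.
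\end{proof}

Let $\|W\|_{(d)}$ be the supremum of $\|\E_{h\in J}W(h)u_h\|_2$ over long $J$ and products $u_h=\prod_{i\le d}T_i^hf_i$. For independent uniform $y,y'$ in a shorter long interval, van der Corput's inequality gives
\begin{equation}\label{eq:vdc}
\|\E_hW(h)u_h\|_2^2\le\E_{y,y'}\E_hW(h+y)W(h+y')\av{u_{h+y},u_{h+y'}}.
\end{equation}
Any part $V(h)$ of the weight on the right contributes at most $\E_{y,y'}\|V\|_{(d-1)}$. Similarly, for even $m$ and any set $B$, shifting $m$ variables by $h$ in a shorter long interval gives
\begin{equation}\label{eq:moment}
\int_BE^m=\E_{\mathbf t\in J^m}\E_hW_{\mathbf t}(h)\int_B\prod_{l}\Phi(t_l+h),\qquad W_{\mathbf t}(h)=\prod_{l\le m}w(t_l+h).
\end{equation}
Any part $V$ of $W_{\mathbf t}$ contributes at most $\E_{\mathbf t}\|V\|_{(d)}$.

\begin{lemma}\label{lem:singular}
If $\sum_{q:D\mid q}\|\psi_q\|_1\le Q^{o(1)}D^{-c}$ for all $D\ge1$, then $w$ is admissible.
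\end{lemma}
\begin{proof}
We may assume $c\le1$. For a tuple $\mathbf q$ of moduli put $a(\mathbf q)=\prod\|\psi_{q_l}\|_1$ and
\[
\Delta(\mathbf q)=\prod_lq_l/\lcm(\mathbf q)=\prod_l\gcd(q_l,\lcm(q_1,\dots,q_{l-1})).
\]
The divisor bound gives $\sum a\Delta^c\le Q^{o(1)}$ for tuples of fixed length. For any shifts, the mean of $\prod_l|\psi_{q_l}(h+y_l)|$ is at most $a\Delta$. Let $N_d(n,M)$ be the supremum of $\|W\|_{(d)}$ over all shifts and all sums $W$ of such products over sets of $n$-tuples with $\Delta\le M$. Discarding in \eqref{eq:vdc} the pairs with $\Delta(\mathbf q,\mathbf q')>M^{3/c}$, we get
\[
N_d(n,M)^2\le N_{d-1}(2n,M^{3/c})+Q^{o(1)}/M.
\]
A product has mean zero unless the highest power of each prime occurs in two moduli, which forces $\Delta\ge(Q/2)^{n/2}$. So $N_0(n,M)$ is negligible for smaller $M$. Take $M=Q^{c'm}$ with $c'$ small in terms of $c,d$. The tuples with $\Delta>M$ contribute $Q^{o(1)}M^{-c}$ to \eqref{eq:moment}, and the others at most $N_d(m,M)$. Hence $\|E\|_m\lesssim_mQ^{-c''}$ with $c''$ independent of $m$.
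\end{proof}

The next lemma plays the role of the Ionescu--Wainger theorem \cite{IW}. Its repeated squaring was suggested by the Fourier growth bounds of \cite{CHHL}.

\begin{lemma}\label{lem:regular}
Suppose that $\psi_q=\prod_{p\mid q}\psi_p$ for squarefree $q$ and $\psi_q=0$ otherwise. If $\psi_p=O(1)$ and
\begin{equation}\label{eq:weil}
\Big|\E_{h\bmod p}e(ah/p)\prod_{l\le n}\psi_p(h+y_l)\Big|\lesssim_np^{-1/2}\qquad\text{for all $y_l$ and all }p\nmid a,
\end{equation}
then $w$ is admissible.
\end{lemma}
\begin{proof}
Write $W^{>R}$ for the part of $W$ with denominators greater than $R$, where $1\le R\le Q^{O(1)}$. Consider random weights obtained from $w$ by boundedly many such truncations and products of translates, with independent uniform shifts from long intervals. We claim that they satisfy
\begin{equation}\label{eq:sixth}
\E\sum_{a/q\text{ reduced}}q\,|\hat W(a/q)|^6\le Q^{o(1)}.
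\end{equation}
The sum is a trigonometric polynomial in the shifts, so we may take them uniform modulo $\prod_{p\le Q}p$. The indicator of an interval of integers in $[1,Q^{O(1)}]$ is an integral of the functions $q^{i\tau}$ against a measure of mass $O(\log Q)$. Hence $W$ is a combination, of mass $Q^{o(1)}$, of products $\prod_pW_p$ with independent factors. Each $W_p$ arises from $1+\psi_p$ by multiplying translates and by multiplying non-constant parts with unimodular numbers.

By \eqref{eq:weil}, $\hat W_p=O(p^{-1/2})$ away from $0$. The mean of a product of random translates of $W_p,W_p'$ therefore has conditional expectation $\hat W_p(0)\hat W_p'(0)$ and conditional variance $O(1/p)$. By induction, $\hat W_p(0)-1$ is bounded and has mean and mean square $O(1/p)$. So each local factor in \eqref{eq:sixth} is $1+O(1/p)$, as required.

Next we show by induction on $d$ that
\begin{equation}\label{eq:tail}
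\E\|W^{>R}\|_{(d)}\le Q^{o(1)}R^{-c_d}.
\end{equation}
For $d=0$ the left side is negligible. Otherwise apply \eqref{eq:vdc} to $W^{>R}$, renamed $W$, and split the weight on the right at denominator $R^{1/12}$. The large denominators are covered by the inductive hypothesis. With $\hat u_h(\zeta)=\E_ye(\zeta y)u_{h+y}$, each remaining frequency $\beta$ contributes
\[
\E_he(\beta h)\sum_\zeta\hat W(\zeta+\beta)\overline{\hat W(\zeta)}\av{\hat u_h(\zeta+\beta),\hat u_h(\zeta)}.
\]
By the large sieve this is $O(\max|\hat W|^2)$, whose expectation is at most $Q^{o(1)}R^{-1/3}$ by \eqref{eq:sixth}. There are at most $R^{1/6}$ such $\beta$. This proves \eqref{eq:tail}, and with it the first bound in \eqref{eq:adm}.

For the second bound let $r$ be uniform modulo $\prod_{p\le Q}p$, and put $\phi_q(r)=\E_{h\in J}\Phi(h)\psi_q(h+r)$. The part of $W_{\mathbf t}$ with denominators at most $R$ is its convolution in $r$ with a kernel bounded by $R^2$. Undoing the shift for this part of \eqref{eq:moment}, we obtain
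\begin{equation}\label{eq:decouple}
\int_BE^m\le Q^{o(1)}R^{-c_d}+R^2\sup_B\E_r\Big(\sum_q\phi_q(r)\Big)^m.
\end{equation}
For a mean zero Hilbert space valued $Y$, Taylor's formula gives
\[
\E\|v+Y\|^m\le(\|v\|^2+C_m\E\|Y\|^2)^{m/2}+C_m\E\|Y\|^m.
\]
Applying this to one prime at a time yields an inequality of Rosenthal type (compare \cite{GLZ}):
\[
\E_r\Big(\sum_q\phi_q\Big)^m\le Q^{o(1)}\sum_{g\le Q}\E_r\Big(\sum_{q:g\mid q}\E(\phi_q^2\mid r\bmod g)\Big)^{m/2}.
\]
The inner sum is trivially at most $Q^{o(1)}\eta^2Q/g$. By the large sieve and \eqref{eq:weil} it is also at most $Q^{o(1)}g/Q$. So the whole expression is at most $Q^{1+o(1)}\eta^{m/2}$. For dyadic $1/Q\le\eta_0\le1$ take $B=\{\eta\le\eta_0,\ |E|>Q^\ep\eta_0^{c_d/8}\}$ and $R=\eta_0^{-m/8}$, assuming $c_d\le1$. Then \eqref{eq:decouple} gives $\mu(B)\lesssim Q^{2-\ep m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:major}]
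For the primes, $\psi_q$ is multiplicative, supported on squarefree $q$, and $\|\psi_p\|_1=2/p$. So Lemmas~\ref{lem:singular} and~\ref{lem:max} apply.

For a polynomial let $r_q(h)$ count the solutions of $P(n)=h$ modulo $q$. Then $\psi_q=\prod_{p^k\|q}(r_{p^k}-r_{p^{k-1}})$. We have $\psi_p=O(1)$, and \eqref{eq:weil} follows from Bombieri's bound $O(\sqrt p)$ for exponential sums along curves \cite[Theorem 6]{Bom}. Indeed, on each component of the curve $\{P(n_l)=h+y_l\text{ for all }l\}$ the function $h$ is non-constant and of bounded degree. By Hensel's lemma, only the $n$ with $p^{\lfloor k/2\rfloor}\mid P'(n)$ contribute to $\psi_{p^k}$. Hence $\|\psi_{p^k}\|_1\lesssim\min(p^{-1},p^{-ck})$ for $k\ge2$, and the powerful moduli satisfy the hypothesis of Lemma~\ref{lem:singular}.

Write $q=gq'$ with $g$ powerful and $q'$ squarefree and coprime to $g$. If $g\le Q^{1-\gamma}$, fix $g$ and the class of $h$ modulo $g$. Lemmas~\ref{lem:regular} and~\ref{lem:max} apply to the sum over $q'$ and the transformations $T_i^g$. Summing costs $\sum_g\|\psi_g\|_1\le Q^{o(1)}$. For the remaining terms fix $q'<Q^\gamma$ and the class of $h$ modulo $q'$, and use Lemma~\ref{lem:singular} instead. This costs $Q^{\gamma+o(1)}$, which is acceptable for small $\gamma$. Multiplicative signs affect none of the hypotheses.
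\end{proof}

\section{Minor arcs}\label{sec:minor}
For the von Mangoldt function, \cite[Theorem 6]{Len} and \cite[Proposition 1.2]{KMTT} give
\[
\Big\|\Lambda-\sum_{q\le Q}\psi_q\Big\|_{U^{d+1}[N]}\lesssim_AQ^{-c}+(\log N)^{-A}\qquad\text{for }Q\le\exp(\log^{1/10}N).
\]
Since $\|A_N^w\|_2\lesssim\|w\|_{U^{d+1}[N]}$ by Cauchy--Schwarz, this case of Theorem~\ref{thm:minor} follows.

From now on $\Lambda$ comes from a polynomial of degree $s$. We compare polynomial and linear progressions on nilsequences, as is done in \cite{AS}. Call a quantity \emph{moderate} if it is at most $\exp((\log\log N)^{O(1)})$. A nilsequence is moderate if it is bounded by $1$ and has bounded degree, dimension $(\log\log N)^{O(1)}$, and moderate complexity and Lipschitz norm. We use the terminology of \cite{LSS} and the following results.
\begin{enumerate}
\item[(a)] \cite[Theorem 1.1]{KKL} Let $a_0=0$ and let $|f_i|\le1$ be supported on an interval of length $O(N)$. For some $k$ and each $i$, the average of $\prod_{l=0}^df_l(x+a_lP(n))$ over $x\le N$ and $n\le N'$ is $O(\|f_i\|_{U^k}^c+N^{-c})$ when $N'\approx N^{1/s}$. The loss for smaller $N'$ is polynomial in $N^{1/s}/N'$.
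\item[(b)] \cite[Theorem 1.2]{LSS} If $|f|\le1$ and $1/\|f\|_{U^k}$ is moderate, then $f$ has correlation $1/\text{moderate}$ with a moderate nilsequence.
\item[(c)] \cite[Theorem 3]{Len} Let $G/\Gamma$ have step $k$, bounded degree, dimension at most $D$, and complexity at most $R$, where $D,R\ge2$. Let $F$ have a vertical frequency $\xi$ on the last non-trivial term $G_{(k)}$ of the lower central series, with height and Lipschitz norm at most $R$. Put $R'=R^{D^{O(1)}}$. If $M\ge R'$ and $|\E_{n\le M}F(g(n)\Gamma)|\ge1/R$, then there are horizontal characters $\chi$ with $|\chi|,\|\chi\circ g\|_{C^\infty[M]}\le R'$ whose joint kernel $G'$ satisfies $\xi(G'_{(k)})=0$.
\item[(d)] \cite[Appendix B]{LSS} Given any horizontal characters with these bounds, $g=\varepsilon g'\gamma$, where $g'$ lies in their joint kernel, $\varepsilon$ is smooth, and $\gamma$ is rational and periodic modulo $\Gamma$, all with bounds $R^{D^{O(1)}}$.
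\end{enumerate}

Put $U=N^{1-1/2s}$.

\begin{lemma}\label{lem:nil}
Let $G/\Gamma$ be as in (c), with $D\le(\log\log N)^{O(1)}$ and $\log R\le(\log N)^{1/3+o(1)}$, and let $g$ be a polynomial sequence. There is $q_0\le R^{D^{O(1)}}$ such that
\[
\Big|\sum_{n\in A}\big(F(g(P(n)+u)\Gamma)-F(g(P(n)+u')\Gamma)\big)\Big|\le N^{1/s}/R
\]
for all $F$ of Lipschitz norm at most $R$, all progressions $A\subset[1,O(N^{1/s})]$, and all $u\equiv u'\pmod{q_0}$ in $[0,U]$.
\end{lemma}
\begin{proof}
By induction on the step $k$, the case $k=0$ being trivial. Let $G'$ be the joint kernel of \emph{all} horizontal characters with $|\chi|,\|\chi\circ g\|_{C^\infty[N]}\le R_1$, where $R_1=R^{D^{O(1)}}$ is large. Expand $F$, with error $o(1/R)$, into $R^{D^{O(1)}}$ vertical characters.

Suppose that one of these, with frequency $\xi$, has a sum of size at least $N^{1/s}R^{-D^{O(1)}}$ along $P(A)+u$. By (c) we get characters $\chi$ such that the coefficient of $n^l$ in $\chi\circ g(P(n)+u)$ is within $R'N^{-l/s}$ of a rational with denominator at most $R'$. Comparing coefficients from the top down, the coefficient of $h^l$ in $\chi\circ g(h)$ is within $R'N^{-l}$ of such a rational for $l\ge1$, with a larger $R'$. So a multiple of each $\chi$ occurs in the definition of $G'$, and $\xi(G'_{(k)})=0$. We may therefore assume that $F$ is $G'_{(k)}$-invariant.

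Factor $g=\varepsilon g'\gamma$ by (d), and let $q_0$ be divisible by the period of $\gamma$. Split $A$ into $R^{D^{O(1)}}$ progressions on which, for both $u$ and $u'$, $\varepsilon$ is nearly a constant $\varepsilon_0$ and $\gamma\Gamma=\gamma_0\Gamma$. The functions $F(\varepsilon_0\,\cdot\,\gamma_0\Gamma)$ descend to $G'/G'_{(k)}\Gamma'$, where $\Gamma'$ is a lattice in $G'$ contained in all $\gamma_0\Gamma\gamma_0^{-1}$. The values of $\gamma$ have a common denominator, so the complexity and the Lipschitz norms are $R^{D^{O(1)}}$. This nilmanifold has smaller step, and neither it nor $g'$ depends on $F,A,u,u'$. Apply the inductive hypothesis.
\end{proof}

We also need (b) for certain unbounded functions. Norms are normalized on an interval of length $\approx N$.

\begin{lemma}\label{lem:robust}
Suppose that $\|\phi\|_m\lesssim_m1$ for all $m<\infty$, and that $|\av{\phi,f}|\lesssim\|f\|_{U^k}^c+N^{-c}$ whenever $|f|\le1$. If $1/\|\phi\|_1$ is moderate, then $\phi$ has correlation $1/\text{moderate}$ with a moderate nilsequence.
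\end{lemma}
\begin{proof}
Let $\delta\le\min(\|\phi\|_1,1/\log N)$ with $1/\delta$ moderate. By the Hahn--Banach theorem, $\phi$ is within $\delta^4$ in $L^1$ of a combination $\phi'$ of $U^k$ dual functions of functions bounded by $1$, with coefficient sum at most $\delta^{-C}$. Pair this approximation with $\phi1_{|\phi|\le1/\delta}$, which differs from $\phi$ by $O_m(\delta^{m-1})$ in $L^1$. For large $m$ we get $|\av{\phi,\phi'}|\gtrsim\delta^2$.

Thus a Gowers inner product with $\phi$ at one vertex and bounded functions at the others is at least $\delta^{O(1)}$. The dual function for any other vertex is bounded by $O(\|\phi\|_1)$. Inserting it at that vertex and using the Gowers--Cauchy--Schwarz inequality shows that its $U^k$ norm is at least $\delta^{O(1)}$. By (b) we can replace the function at that vertex by a moderate nilsequence. Do this at each vertex in turn, fix the increments, and remove the interval cutoff by Fourier expansion.
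\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor} for polynomials]
Put $Q_*=\exp(\log^{1/3}N)$, rounded to a power of $2$, and $\upsilon=\Lambda-\sum_{q\le Q_*}\psi_q$. By Theorem~\ref{thm:major} and transference it suffices to show that
\[
\big|\E_{x,h\le N}\upsilon(h)\Psi_x(h)\big|\le(\log N)^{-2},\qquad\Psi_x(h)=\prod_{i=0}^df_i(x+a_ih),
\]
for large $N$ and all functions $|f_i|\le1$ on $\Z$. Suppose not. The dual function of this form for any $f_i$ satisfies the hypotheses of Lemma~\ref{lem:robust}. For the part $\Lambda$ this follows from (a) and summation by parts. For the rest, Theorem~\ref{thm:major} bounds the $L^m$ norms, and splitting at denominator $R$ bounds the form by $O(R^C\|f_i\|_{U^k}+R^{-c})$. So we can replace the $f_i$ in turn by moderate nilsequences, keeping the form at least $1/\text{moderate}$.

Fix $x$, and put $B(u)=\E_{h\le N}\Lambda(h)\Psi_x(h+u)$ and $E_q=\E_{h\le N}\psi_q(h)\Psi_x(h)$. By Lemma~\ref{lem:nil} and summation by parts, $B$ is within $Q_*^{-5}$ of a $q_0$-periodic function on $[0,U]$. Here $q_0$ depends on $x$, and $\log q_0\le(\log\log N)^C\log Q_*$. Since $P'(n)\lesssim UN^{-1/2s}$, the weight $\Lambda$ has its limiting distribution modulo $q$ on intervals of length $U$, up to a power saving. In terms of Ramanujan sums, for $q\le N^{o(1)}$ this reads
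\[
E_q=\E_{u\le U}B(u)c_q(u)+O(N^{-c}).
\]
Hence $\sum_{q\mid q_0}E_q=B(0)+O(Q_*^{-5})$, and $E_q=O(Q_*^{-4})$ if $q\le Q_*$ and $q\nmid q_0$. It follows that
\[
\E_h\upsilon(h)\Psi_x(h)=\sum_{q\mid q_0,\ q>Q_*}E_q+O(Q_*^{-1}).
\]
Averaging Theorem~\ref{thm:major} over independent signs at the prime powers gives $\E_x\sum_qq^{2c}|E_q|^2\lesssim1$ for some $c>0$, the sum being over $\log^2q\le\frac12\log N$. On the other hand,
\[
\sum_{q\mid q_0,\ q>Q_*}q^{-2c}\le Q_*^{-c}\prod_{p\mid q_0}(1-p^{-c})^{-1}\le Q_*^{-c}\exp\big(C(\log q_0)^{1-c}\big)\le Q_*^{-c/2}.
\]
By Cauchy--Schwarz the form is $O(Q_*^{-c/4})$. This is a contradiction, since $Q_*^{c/4}$ is not moderate.
\end{proof}

\begin{thebibliography}{KMPWW}
\bibitem[AS]{AS} D. Altman, M. Sawhney, \emph{On polynomial progressions via transference}, preprint, 2025.
\bibitem[BGKL]{BGKL} L. Babai, A. G\'al, P. Kimmel, S. Lokam, \emph{Communication complexity of simultaneous messages}, SIAM J. Comput. 33 (2003).
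\bibitem[BL]{BL} V. Bergelson, A. Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147 (2002).
\bibitem[Bom]{Bom} E. Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. 88 (1966).
\bibitem[Bo89]{Bo89} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, with an appendix joint with H. Furstenberg, Y. Katznelson, D. Ornstein, Publ. Math. IH\'ES 69 (1989).
\bibitem[Bo90]{Bo90} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990).
\bibitem[CHHL]{CHHL} E. Chattopadhyay, P. Hatami, K. Hosseini, S. Lovett, \emph{Pseudorandom generators from polarizing random walks}, Theory Comput. 15 (2019).
\bibitem[FK]{FK} J. Fornal, B. Krause, \emph{Double recurrence and almost sure convergence: primes and weighted theory}, arXiv:2603.22203.
\bibitem[GLZ]{GLZ} E. Gin\'e, R. Lata\l a, J. Zinn, \emph{Exponential and moment inequalities for $U$-statistics}, High Dimensional Probability II, 2000.
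\bibitem[IW]{IW} A. Ionescu, S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. 19 (2006).
\bibitem[JMW]{JMW} Z. Jiang, K. Munagala, K. Wang, \emph{Approximately stable committee selection}, arXiv:1910.14008.
\bibitem[JP]{JP} D. Jetchev, K. Pietrzak, \emph{How to fake auxiliary input}, TCC 2014.
\bibitem[KKL]{KKL} N. Kravitz, B. Kuca, J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.
\bibitem[KMPWW]{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.
\bibitem[KMT]{KMT} B. Krause, M. Mirek, T. Tao, \emph{Pointwise ergodic theorems for non-conventional bilinear polynomial averages}, Ann. of Math. 195 (2022).
\bibitem[KMTT]{KMTT} B. Krause, H. Mousavi, T. Tao, J. Ter\"av\"ainen, \emph{Pointwise convergence of bilinear polynomial averages over the primes}, arXiv:2409.10510.
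\bibitem[Len]{Len} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.
\bibitem[LSS]{LSS} J. Leng, A. Sah, M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17995.
\bibitem[Oa]{Oa} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint, github.com/openai/math, 2026.
\bibitem[Ob]{Ob} OpenAI, \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprint, github.com/openai/math, 2026.
\bibitem[Tao06]{Tao06} T. Tao, \emph{Szemer\'edi's regularity lemma revisited}, Contrib. Discrete Math. 1 (2006).
\bibitem[Tao08]{Tao08} T. Tao, \emph{Norm convergence of multiple ergodic averages for commuting transformations}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem[Wal]{Wal} M. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012).
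\bibitem[ZK]{ZK} P. Zorin-Kranich, \emph{A double return times theorem}, arXiv:1506.05748.
\end{thebibliography}
\end{document}
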